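\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\EE}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\QM}{\mathcal Q}
\newcommand{\mI}{\mathcal I}
\newcommand{\mC}{\mathcal C}
\newcommand{\mA}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\mL}{\mathscr L}
\newcommand{\bG}{\mathbf G}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\viol}{viol}
\newcommand{\prank}{\operatorname{rank}_{\mathrm{psd}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
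\newtheorem{remark}{Remark}[section]

\title[The optimal size of a sparse matrix Positivstellensatz]{The Optimal Size of a Correlative-Sparse Matrix Positivstellensatz with Applications to Semidefinite Extension Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The correlative-sparse Positivstellensatz holds for polynomial matrices with commuting summands, but not for general ones. We determine the price of dropping commutation. Consider $m\times m$ polynomial matrices of fixed degree on a box, with $t$ cliques of at most $w$ variables and relative positivity margin $\eps$. They admit sparse certificates of size $t\,\eps^{-O(m+w)}$. Conversely, every semidefinite program that certifies them, whatever its form, has size $\eps^{-\Omega(m+w)}$ in the worst case. Hence the dependence on $m$ is linear under commutation and exponential without it. The lower bound is unconditional. It follows from a general theorem that converts sum-of-squares degree into semidefinite size, proved by iterating a dimension-free inequality for matrix square roots. The same theorem shows that polynomial-size semidefinite approximations of the matrix cube problem lose a factor $m^{\Omega(1)}$. It also gives the optimal bound $2^{\Omega(n)}$ for semidefinite representations of the cut polytope and for semidefinite relaxations that beat a random assignment for Max-3XOR. The bounds of Lee, Raghavendra and Steurer for the cut polytope and for constraint satisfaction are $2^{\Omega(n^{2/13})}$ and quasi-polynomial, respectively.
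\end{abstract}

\maketitle

\section{Introduction}
A Positivstellensatz turns the positivity of a polynomial on a semialgebraic set into an algebraic identity. When the identity is built from sums of squares (SOS), it can be found by solving a semidefinite program (SDP). In this way Putinar's theorem \cite{Putinar} underlies the moment--SOS hierarchy of Lasserre \cite{Las01}. Scherer and Hol \cite{SH} extended the theorem to symmetric $m\times m$ polynomial matrices $F(\bx)$ that are positive definite on a set
\begin{equation}\label{eq:K}
\K=\{\bx\in\RR^n\mid G_1(\bx)\succeq0,\ldots,G_s(\bx)\succeq0\}.
\end{equation}

The resulting SDPs are too large when there are many variables. The standard remedy is correlative sparsity \cite{Waki}, where $F$ is a sum of $t$ terms, each involving a clique of at most $w$ variables. For $m=1$, the running intersection property (RIP) and local Archimedean conditions guarantee a certificate that splits along the cliques \cite{Las06,KM}. Its size is linear in $t$ and exponential only in $w$.

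Miller, Wang and Guo \cite[Example~5.1]{MWG} found that this statement is false for $m=2$. Guo \cite{Guo} recovered it when the summands of $F$ commute on $\K$. Both results concern one particular cone, the sum of the local matrix quadratic modules. They leave open the question that matters for computation: without commutation, is there some other semidefinite certificate of comparable size?

A negative answer requires lower bounds against all SDPs. The basic results of this kind are due to Lee, Raghavendra and Steurer \cite{LRS}. They proved that exact semidefinite representations have size $2^{\Omega(n^{2/13})}$ for the cut polytope and $2^{\Omega(n^{1/13})}$ for certain stable set polytopes. A Positivstellensatz need only certify matrices with a positivity margin, so it is an approximate representation. For approximation of constraint satisfaction problems, the bound of \cite{LRS} is only $n^{\Omega(\log n/\log\log n)}$. More is known for linear programs: Kothari, Meka and Raghavendra \cite{KMR} obtained $2^{n^{\Omega(1)}}$ for approximation, and G\"o\"os, Jain and Watson \cite{GJW} obtained $2^{\Omega(n/\log n)}$ for stable set polytopes.

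\vskip 5pt
\noindent{\itshape Contributions.}
We answer the question above, and prove semidefinite lower bounds of optimal order in order to do so.

(i) We prove that lower bounds on SOS degree lift to lower bounds on the size of arbitrary SDPs (Theorem~\ref{th:lift}). When the degree is linear in the number of variables, the size bound is exponential and the number of variables grows only by a constant factor.

(ii) We determine the size of a correlative-sparse matrix Positivstellensatz up to a constant factor in the exponent. A multiplier in auxiliary variables gives a sparse certificate without any commutation hypothesis (Theorem~\ref{th:psatz}). For matrices of fixed degree at least two with $\eps I_m\preceq F\preceq I_m$ on a box, the resulting sizes are as follows (Theorems~\ref{th:upper} and~\ref{th:lower}).
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{ll}
\hline
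commuting summands, sufficient size & $t\,m\,\eps^{-O(w)}$\\
arbitrary summands, sufficient size & $t\,\eps^{-O(m+w)}$\\
arbitrary summands, necessary size & $\eps^{-\Omega(m+w)}$, with $t\le (m+w)/\eps$\\
\hline
\end{tabular}
\end{center}
The upper bounds are short consequences of known results. The main point is the lower bound. Its exponential dependence on $m$ already occurs for linear matrices with one variable in each clique.

(iii) We derive further consequences. Approximating the matrix cube problem of Ben-Tal and Nemirovski \cite{BTN} within a factor $\theta$ requires SDPs of size $2^{m/\theta^{O(1)}}$ (Theorem~\ref{th:cube}). The three bounds of \cite{LRS} quoted above all improve to $2^{\Omega(n)}$ (Corollaries~\ref{cor:poly} and~\ref{cor:csp}).

\vskip 5pt
We follow the strategy of \cite{LRS}: a small positive semidefinite factorization of a pattern matrix is converted into a nearly low-degree SOS. In \cite{LRS} the conversion uses quantum entropy maximization. Here it is exact, and proceeds one coordinate at a time while controlling a Frobenius norm. Our comparisons are with the bounds we could verify. We also have an unconfirmed recollection of a recently announced exponential bound for the perfect matching polytope, obtained by Fourier smoothing of matrix factors. We claim no priority for that general idea, and nothing below depends on it.

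\vskip 5pt
Section~\ref{sec:pre} fixes notation and recalls the tools we use. Section~\ref{sec:lift} proves the lifting theorem. Section~\ref{sec:psatz} treats the sparse matrix Positivstellensatz and its size. Section~\ref{sec:app} contains the other applications, and Section~\ref{sec:con} concludes.

\section{Preliminaries}\label{sec:pre}
\subsection{Notation}
We write $[n]=\{1,\ldots,n\}$. The real symmetric $m\times m$ matrices form the space $\bS^m$, and $\bS^m_+$ is its positive semidefinite (PSD) cone. The symmetric polynomial matrices of degree at most $D$ form the space $\bS^m[\bx]_D$. The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector and the \emph{Frobenius} norm of a matrix. Thus $\|A\|\le\tr A$ and $\|A\|\le\|A+B\|$ for $A,B\succeq0$. Expectations over finite sets are uniform. For $z\in\RR^\nu$ and $S\subseteq[\nu]$, put $z^S=\prod_{i\in S}z_i$. The symmetric difference of $S$ and $T$ is $S\triangle T$.

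\subsection{Sparse matrix quadratic modules}
Let $\bG$ be a finite set of symmetric polynomial matrices. The quadratic module $\QM^m(\bG)$ consists of the finite sums of matrices $R^\intercal R$ and $R^\intercal GR$, where $G\in\bG$ and $R$ is a polynomial matrix with $m$ columns. It is \emph{Archimedean} if $C-\|\bx\|^2\in\QM^1(\bG)$ for some $C$.

Sets $\mI_1,\ldots,\mI_t$ covering $[n]$, called \emph{cliques}, satisfy the RIP if they are the nodes of a tree in which the cliques containing any given index form a subtree.

\begin{assumption}\label{as:sparse}
The cliques satisfy the RIP, and $F\in\sum_i\bS^m[\bx_{\mI_i}]$. The set $\K$ in \eqref{eq:K} is nonempty. Its constraints are grouped into sets $\bG_1,\ldots,\bG_t$, where $\bG_i$ involves only $\bx_{\mI_i}$ and generates an Archimedean module $\QM^m(\bG_i)$ in these variables.
\end{assumption}

We say that $F$ has \emph{commuting summands} if $F=\sum_iF_i$ for some $F_i\in\bS^m[\bx_{\mI_i}]$ that commute pairwise at each point of $\K$.

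\begin{theorem}[{\cite[Theorem~3.4]{Guo}; see \cite{Las06,KM} for $m=1$}]\label{th:guo}
Under Assumption~\ref{as:sparse}, if $F$ has commuting summands and $F\succ0$ on $\K$, then $F\in\sum_i\QM^m(\bG_i)$.
\end{theorem}

\subsection{Semidefinite representations and factorizations}
A subset $\mC$ of a finite-dimensional real vector space has a \emph{semidefinite representation of size $r$} if
\[
\mC=\{F\mid \text{there is } h \text{ with } (F,h)\in\mathcal E \text{ and } \mA(F,h)\succeq0\}
\]
for an affine space $\mathcal E$ and an affine map $\mA$ into $\bS^r$. We then say briefly that $\mC$ has size $r$. The sizes of several PSD blocks add up. Auxiliary variables and linear equations are not counted, and the coefficients are arbitrary real numbers.

\begin{definition}\label{def:test}
Fix cliques $\mI_1,\ldots,\mI_t$ and integers $m,D\ge1$. A \emph{test} is a set $\mC\subseteq\sum_i\bS^m[\bx_{\mI_i}]_D$ that has a semidefinite representation and whose members are PSD on $[-1,1]^n$. It is \emph{$\eps$-accurate} if it contains every $F$ in this space with
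\begin{equation}\label{eq:margin}
\eps I_m\preceq F(\bx)\preceq I_m\qquad\text{for all }\bx\in[-1,1]^n.
\end{equation}
\end{definition}

Truncated quadratic modules and preorderings of the box, dense or sparse, give tests. So do certificates with fixed multipliers or additional variables.

For a finite nonnegative matrix $M$, let $\prank M$ be the least $r$ such that $M(a,y)=\tr(A_aB_y)$ for some $A_a,B_y\in\bS^r_+$. The next two lemmas are standard; see \cite{GPT} and \cite{BDP,LRS}. We include short proofs of the forms we need.

\begin{lemma}\label{lem:factor}
Let $\mC$ have size $r$. Take finitely many points $F_y\in\mC$ and finitely many affine functions $\ell_a$ that are nonnegative on $\mC$. Then $\prank\,(\ell_a(F_y))_{a,y}\le r+1$.
\end{lemma}
\begin{proof}
Let $p_0$ be a relative interior point of the set of feasible pairs $(F,h)$. At every feasible pair, the matrix $\mA(F,h)$ vanishes on $\ker\mA(p_0)$. Replace $\mathcal E$ by the affine hull of the feasible set, and compress $\mA$ to the range of $\mA(p_0)$. The feasible set is unchanged, and now $\mA(p_0)\succ0$. By SDP duality there are $Z_a\succeq0$ and $c_a\ge0$ with $\ell_a(F)=\tr(Z_a\mA(F,h))+c_a$ on $\mathcal E$. Take $A_a=Z_a\oplus c_a$ and $B_y=\mA(F_y,h_y)\oplus1$, where $(F_y,h_y)$ is feasible.
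\end{proof}

\begin{lemma}\label{lem:scale}
If $M\neq0$ and $\prank M=r$, then $M$ has a factorization in $\bS_+^r$ with $\|A_a\|\le\max M$ and $\|B_y\|\le r$ for all $a,y$.
\end{lemma}
\begin{proof}
By minimality of $r$, the $B_y$ have no common kernel. Hence a matrix $\bar B$ of largest determinant in their convex hull is positive definite. Replacing $A_a$ by $\bar B^{1/2}A_a\bar B^{1/2}$ and $B_y$ by $\bar B^{-1/2}B_y\bar B^{-1/2}$, we may assume $\bar B=I_r$. Then $\tr A_a=\tr(A_a\bar B)\le\max M$. The derivative of $\det(I_r+s(B_y-I_r))$ at $s=0$ is $\tr B_y-r$, and it is nonpositive by maximality.
\end{proof}

\subsection{Pseudo-expectations}
A \emph{pseudo-expectation of order $d\ge1$} on $\{\pm1\}^\nu$ is a linear functional $\mL$ on the real functions on $\{\pm1\}^\nu$ such that
\[
\mL(1)=1,\qquad |\mL(z^S)|\le1\ \text{ for all }S\subseteq[\nu],\qquad
\bigl(\mL(z^{S\triangle T})\bigr)_{|S|,|T|\le d}\succeq0.
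\]
Every feasible point of the $d$-th moment relaxation on $\{\pm1\}^\nu$ gives one, by setting $\mL(z^S)=0$ for $|S|>2d$. Indeed, its moment matrix is PSD with unit diagonal, so all its entries lie in $[-1,1]$.

\section{From SOS degree to semidefinite size}\label{sec:lift}
In this section we show that a small PSD factorization produces a Gram matrix whose entries decay geometrically with the degree. A pseudo-expectation then bounds the size of the factorization from below.

\subsection{A two-point inequality}
For $\lambda\ge2$ and $z\in\{\pm1\}$, let $\omega(z)=(1,\lambda^{-1/2}z)^\intercal$. The essential feature of the following estimate is that it does not depend on $r$.

\begin{lemma}\label{lem:two}
Let $\bar A,H\in\bS^r$ satisfy $\bar A\pm H\succeq0$. Then there is $W\in\bS^{2r}_+$ such that
\[
\bar A+zH=(\omega(z)\otimes I_r)^\intercal\,W\,(\omega(z)\otimes I_r)\quad(z=\pm1),
\qquad
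\|W\|^2\le\|\bar A\|^2+\frac{\lambda^2}{2}\|H\|^2.
\]
\end{lemma}
\begin{proof}
Define $P,Q\in\bS^r$ by $P\pm Q=(\bar A\pm H)^{1/2}$. Then $\bar A=P^2+Q^2$ and $H=PQ+QP$. The matrix
\[
W=\begin{bmatrix}P\\ \sqrt\lambda\,Q\end{bmatrix}
\begin{bmatrix}P& \sqrt\lambda\,Q\end{bmatrix}
\]
is PSD and satisfies the required identity, because $(P+zQ)^2=\bar A+zH$. Since $\|P^2\|\le\|\bar A\|$ and $2\lambda\le\lambda^2$, we have
\[
\|W\|^2=\|P^2\|^2+2\lambda\|PQ\|^2+\lambda^2\|Q^2\|^2
\le\|\bar A\|^2+\lambda^2\bigl(\|PQ\|^2+\|Q^2\|^2\bigr).
\]
Both $P+Q$ and $Q(P-Q)Q$ are PSD. Therefore
\[
0\le\tr\bigl((P+Q)\,Q(P-Q)Q\bigr)=\tr(PQPQ)-\|Q^2\|^2.
\]
It follows that
\[
\|H\|^2=2\|PQ\|^2+2\tr(PQPQ)\ge2\bigl(\|PQ\|^2+\|Q^2\|^2\bigr),
\]
which gives the bound on $\|W\|^2$.
\end{proof}

The last inequality is related to the Powers--St\o rmer inequality \cite{PS}, which also controls a difference of square roots by the difference of the squares.

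\subsection{Gram matrices with decaying entries}
A \emph{gadget with $b$ functions} is a finite set $\X$ together with functions $\chi_1,\ldots,\chi_b:\X\to\{\pm1\}$ such that $1,\chi_1,\ldots,\chi_b$ are orthonormal for the uniform measure. We use two familiar examples.
\begin{itemize}
\item The \emph{index gadget}: $\X=\{\pm1\}^b$, and $\chi_j$ is the $j$-th coordinate.
\item The \emph{inner product gadget}: $\X=\mathbb F_2^\ell$, with its $b=2^\ell-1$ nontrivial characters.
\end{itemize}
Assume $b\ge2$ and fix $\lambda=\sqrt{2b}$. For $a\in\X^\nu$, $y\in[b]^\nu$ and $z\in\{\pm1\}^\nu$, write
\[
\chi_y(a)=\bigl(\chi_{y_1}(a_1),\ldots,\chi_{y_\nu}(a_\nu)\bigr),\qquad
\Omega(z)=\omega(z_1)\otimes\cdots\otimes\omega(z_\nu).
\]
The entries of $\Omega(z)$ are the numbers $\lambda^{-|S|/2}z^S$ for $S\subseteq[\nu]$.

\begin{proposition}\label{prop:gram}
For every map $A:\X^\nu\to\bS^r_+$, there are $y\in[b]^\nu$ and $W\in\bS^{2^\nu r}_+$ such that $\|W\|^2\le\EE\|A(a)\|^2$ and
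\begin{equation}\label{eq:gram}
\EE\bigl[A(a)\mid\chi_y(a)=z\bigr]=(\Omega(z)\otimes I_r)^\intercal\,W\,(\Omega(z)\otimes I_r)
\qquad\text{for all }z\in\{\pm1\}^\nu.
\end{equation}
\end{proposition}
\begin{proof}
We use induction on $\nu$, for all $r$ simultaneously. For $\nu=0$ take $W=A$.

Let $\nu\ge1$, and write $a=(a',a_\nu)$ and $z=(z',z_\nu)$. Put
\[
\bar A(a')=\EE_{a_\nu}A(a',a_\nu),\qquad
H_j(a')=\EE_{a_\nu}\chi_j(a_\nu)A(a',a_\nu)\quad(j\in[b]).
\]
Since $\chi_j$ has mean zero,
\[
\EE_{a_\nu}\bigl[A(a',a_\nu)\mid\chi_j(a_\nu)=z_\nu\bigr]=\bar A(a')+z_\nu H_j(a'),
\]
and this matrix is PSD for both signs. Lemma~\ref{lem:two} gives $A'_j(a')\in\bS^{2r}_+$ with
\begin{equation}\label{eq:step}
\bar A(a')+z_\nu H_j(a')=(\omega(z_\nu)\otimes I_r)^\intercal A'_j(a')(\omega(z_\nu)\otimes I_r)
\end{equation}
and $\|A'_j(a')\|^2\le\|\bar A(a')\|^2+b\|H_j(a')\|^2$. By Bessel's inequality,
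\[
\frac1b\sum_{j=1}^b\|A'_j(a')\|^2\le\|\bar A(a')\|^2+\sum_{j=1}^b\|H_j(a')\|^2\le\EE_{a_\nu}\|A(a',a_\nu)\|^2.
\]
Averaging over $a'$, we find an index $y_\nu$ with $\EE\|A'_{y_\nu}(a')\|^2\le\EE\|A(a)\|^2$.

Apply the induction hypothesis to $A'_{y_\nu}:\X^{\nu-1}\to\bS^{2r}_+$. It gives $y'\in[b]^{\nu-1}$ and $W\in\bS_+^{2^\nu r}$ with $\|W\|^2\le\EE\|A(a)\|^2$ and
\[
\EE\bigl[A'_{y_\nu}(a')\mid\chi_{y'}(a')=z'\bigr]=(\Omega(z')\otimes I_{2r})^\intercal\,W\,(\Omega(z')\otimes I_{2r}).
\]
Now average \eqref{eq:step}, with $j=y_\nu$, over those $a'$ with $\chi_{y'}(a')=z'$. Since $(\Omega(z')\otimes I_{2r})(\omega(z_\nu)\otimes I_r)=\Omega(z)\otimes I_r$, we obtain \eqref{eq:gram} for $y=(y',y_\nu)$.
\end{proof}

\subsection{The lifting theorem}
For $f:\{\pm1\}^\nu\to[0,\infty)$, define the pattern matrix
\[
M_f(a,y)=f(\chi_y(a)),\qquad a\in\X^\nu,\ y\in[b]^\nu.
\]

\begin{theorem}\label{th:lift}
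Let $f:\{\pm1\}^\nu\to[0,\infty)$. Suppose that $\mL(f)\le-\delta<0$ for some pseudo-expectation $\mL$ of order $d$. Then, for every gadget with $b\ge16\nu^2/d^2$ functions,
\[
\prank M_f\ \ge\ \frac{\delta}{\max f}\left(\frac{b\,d^2}{16\,\nu^2}\right)^{d/4}.
\]
\end{theorem}
\begin{proof}
Since $f$ is the square of a polynomial of degree at most $\nu$, we have $d<\nu$, and hence $b\ge16$. Let $r=\prank M_f$, and take a factorization $M_f(a,y)=\tr(A_aB_y)$ as in Lemma~\ref{lem:scale}. Apply Proposition~\ref{prop:gram} to $a\mapsto A_a$. We obtain $y$ and $W$ with $\|W\|\le\max f$.

Split $W$ into $r\times r$ blocks $W_{ST}$, indexed by $S,T\subseteq[\nu]$, and put $g_{ST}=\tr(W_{ST}B_y)$. The matrix $g$ is symmetric. It is PSD because
\[
c^\intercal gc=\tr\bigl((c\otimes I_r)^\intercal W(c\otimes I_r)B_y\bigr)\ge0
\qquad\text{for all }c\in\RR^{2^\nu}.
\]
By the Cauchy--Schwarz inequality, $\|g\|\le\|W\|\,\|B_y\|\le r\max f$. Average the identity $f(\chi_y(a))=\tr(A_aB_y)$ over those $a$ with $\chi_y(a)=z$. By \eqref{eq:gram},
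\begin{equation}\label{eq:fgram}
f(z)=\sum_{S,T\subseteq[\nu]}g_{ST}\,\lambda^{-(|S|+|T|)/2}\,z^{S\triangle T}.
\end{equation}

Apply $\mL$ to \eqref{eq:fgram}. The terms with $|S|,|T|\le d$ contribute the inner product of two PSD matrices, which is nonnegative. Every other term has $|S|+|T|>d$. There are $\binom{2\nu}{j}$ pairs with $|S|+|T|=j$, and $|\mL(z^{S\triangle T})|\le1$. Thus the Cauchy--Schwarz inequality gives
\[
\delta\le\|g\|\Bigl(\sum_{j>d}\binom{2\nu}{j}\lambda^{-j}\Bigr)^{1/2}.
\]
Let $\beta=\lambda d/(2\nu)$, so that $\beta^2=bd^2/(2\nu^2)\ge8$. Then
\[
\sum_{j>d}\binom{2\nu}{j}\lambda^{-j}\le\beta^{-d}\Bigl(1+\frac\beta\lambda\Bigr)^{2\nu}\le\Bigl(\frac e\beta\Bigr)^d.
\]
Consequently $r\max f\ge\delta\,(\beta^2/e^2)^{d/4}$. The theorem follows from $2e^2<16$.
\end{proof}

\begin{remark}
The matrix size doubles at each step of Proposition~\ref{prop:gram}. This costs nothing, because only the Frobenius norm of $W$ is used. Moreover, \eqref{eq:fgram} is an exact identity, so no approximation error is amplified by the possibly exponential density of $\mL$.
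\end{remark}

\section{A sparse matrix Positivstellensatz of optimal size}\label{sec:psatz}
We first construct sparse certificates without commutation and count their size. We then use Theorem~\ref{th:lift} to show that no SDP does essentially better.

\subsection{A Positivstellensatz without commutation}
The following identity is the quadratic case of the integral representation behind Reznick's uniform denominators \cite{Reznick}.

\begin{lemma}\label{lem:reznick}
For $m,k\ge1$ there are unit vectors $u_1,\ldots,u_L\in\RR^m$ and numbers $c_l>0$, with $L\le\binom{m+2k+1}{m-1}$, such that for all $X\in\bS^m$ and $v\in\RR^m$,
\[
\|v\|^{2k-2}\,v^\intercal Xv=\sum_{l=1}^Lc_l\,(u_l^\intercal v)^{2k}\Bigl(u_l^\intercal Xu_l-\frac{\tr X}{m+2k}\Bigr).
\]
\end{lemma}
\begin{proof}
We may assume $\|v\|=1$. Let $u$ be uniform on the unit sphere and let $\gamma_k=\EE(u^\intercal v)^{2k}$. Then $\gamma_{k+1}=\gamma_k(2k+1)/(m+2k)$. By orthogonal invariance, $\EE(u^\intercal v)^{2k}uu^\intercal$ is a combination of $I_m$ and $vv^\intercal$. Its trace is $\gamma_k$, and its quadratic form takes the value $\gamma_{k+1}$ at $v$. Hence it equals $\gamma_k(I_m+2k\,vv^\intercal)/(m+2k)$, and
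\[
\EE\,(u^\intercal v)^{2k}\Bigl(u^\intercal Xu-\frac{\tr X}{m+2k}\|u\|^2\Bigr)=\frac{2k\gamma_k}{m+2k}\,v^\intercal Xv.
\]
The integrand is a form of degree $2k+2$ in $u$. These forms span a space of dimension $\binom{m+2k+1}{m-1}$. By Carath\'eodory's theorem, a positive cubature formula with at most that many nodes integrates all of them exactly.
\end{proof}

\begin{theorem}\label{th:psatz}
Let Assumption~\ref{as:sparse} hold, and let $F\succ0$ on $\K$. Choose $k\ge1$ with $(m+2k)F\succ\tr(F)I_m$ on $\K$. Then
\[
\|v\|^{2k-2}\,v^\intercal F(\bx)v=\sum_{l=1}^Lc_l\,(u_l^\intercal v)^{2k}f_l(\bx)
\qquad\text{with}\quad f_l\in\sum_{i=1}^t\QM^1(\bG_i).
\]
Conversely, any such identity implies that $F\succeq0$ on $\K$.
\end{theorem}
\begin{proof}
A suitable $k$ exists because $\K$ is compact. The scalar polynomials
\begin{equation}\label{eq:fl}
f_l=u_l^\intercal Fu_l-\frac{\tr F}{m+2k}
\end{equation}
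lie in $\sum_i\RR[\bx_{\mI_i}]$ and are positive on $\K$. Apply Theorem~\ref{th:guo} with $m=1$ to each of them, and use Lemma~\ref{lem:reznick}. The converse is immediate.
\end{proof}

On a box we can count the size explicitly.

\begin{theorem}\label{th:upper}
Let $\mI_1,\ldots,\mI_t$ satisfy the RIP, with $|\mI_i|\le w$. Let $m,D\ge1$ and $0<\eps\le1$.
\begin{enumerate}[\upshape (i)]
\item Some test of size at most $2tm\,(3D^2/\eps)^w$ contains every $F$ that satisfies \eqref{eq:margin} and has commuting summands.
\item Some test of size at most $2t\,(25/\eps)^{m-1}(6D^2/\eps)^w$ is $\eps$-accurate.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) Divide $[-1,1]$ into $\lceil2D^2/\eps\rceil\le3D^2/\eps$ equal intervals, and let $\Gamma$ be the set of their midpoints. Markov's inequality for normed spaces \cite{Sar} states that $\sum_j|\partial_jg|\le D^2\max_{[-1,1]^n}|g|$ on $[-1,1]^n$ for every polynomial $g$ of degree at most $D$. Hence
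\begin{equation}\label{eq:grid}
(1-\eps/2)\max_{[-1,1]^n}|g|\le\max_{\Gamma^n}|g|.
\end{equation}
Let $\mathcal D$ consist of those $F$ that agree on $\Gamma^n$ with $\sum_iZ_i(\bx_{\mI_i})$ for some maps $Z_i:\Gamma^{\mI_i}\to\bS^m_+$. This set has size at most $tm|\Gamma|^w$. By Theorem~\ref{th:guo}, it contains every $F$ with commuting summands that is positive definite on the box. Put
\[
\mC=\bigl\{F\ \big|\ F-\tfrac\eps2I_m\in\mathcal D,\ \ (2-\tfrac\eps2)I_m-F\in\mathcal D\bigr\}.
\]
Then $\mC$ contains the required matrices. If $F\in\mC$ and $\|v\|=1$, then $|v^\intercal Fv-1|\le1-\eps/2$ on $\Gamma^n$. By \eqref{eq:grid}, $v^\intercal Fv\ge0$ on the box. So $\mC$ is a test.

(ii) Take $k=\lceil m/\eps\rceil$. If $F$ satisfies \eqref{eq:margin}, then the polynomials \eqref{eq:fl} satisfy $\eps/2\le f_l\le1$ on the box. Require each $f_l$ to belong to the scalar test from (i) with margin $\eps/2$. By Lemma~\ref{lem:reznick}, this defines an $\eps$-accurate test. Its size is at most $2tL(6D^2/\eps)^w$. For $m=1$ we have $L=1$. For $m\ge2$ we have $m+2k+1\le9(m-1)/\eps$, so $L\le(9e/\eps)^{m-1}\le(25/\eps)^{m-1}$.
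\end{proof}

\subsection{Hard systems of parity equations}
The lower bounds start from random systems of equations $z^{e_j}=\sigma_j$, where $|e_j|=3$. Part (iii) of the next lemma is the construction of Grigoriev \cite{Gri} and Schoenebeck \cite{Sch}. Part (ii) uses the familiar separation of small and large coordinates, as in \cite{FKS}. We give the whole proof because we need the three properties together.

\begin{lemma}\label{lem:xor}
Let $\Delta\ge1$ and $p\ge(700\Delta)^4$ be integers, and let $\nu=3p$. There are an integer $N\in[\Delta p/2,\Delta p]$, signs $\sigma_1,\ldots,\sigma_N$, and triples $e_j=\{\alpha_j,\beta_j,\gamma_j\}$ with
\[
1\le\alpha_j\le p<\beta_j\le2p<\gamma_j\le3p,
\]
such that the following statements hold for $\Theta(z)=\sum_{j=1}^N\sigma_jz^{e_j}$.
\begin{enumerate}[\upshape (i)]
\item Each index lies in at most $60\Delta$ triples.
\item $|\Theta(z)|\le100\,\Delta^{9/10}\sum_{i\le2p}z_i^2$ for all $z\in\RR^{2p}\times[-1,1]^p$.
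\item Some pseudo-expectation $\mL$ of order $d\ge\nu/(700\Delta)^4$ satisfies $\mL(\Theta)=N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\tau=\Delta^{1/10}$, $K=\lceil10\Delta/\tau^2\rceil$ and $\rho=p/(220\Delta)^4\ge16$. Draw $\Delta p$ triples independently and uniformly. We require three events.

(a) \emph{Any $s\le\rho$ triples cover at least $7s/4$ indices.} Expose the $3s$ indices of $s$ given triples in turn. Each repeats an earlier one with conditional probability at most $s/p$. A failure needs more than $5s/4$ repetitions. So the failure probability for a given $s\ge1$ is at most
\[
\binom{\Delta p}{s}2^{3s}(s/p)^{5s/4}\le\bigl(8e\Delta(s/p)^{1/4}\bigr)^s\le10^{-s}.
\]

(b) \emph{Any set of $s\le p/\tau^2$ indices in $[2p]$ contains at most $Ks$ of the pairs $\{\alpha_j,\beta_j\}$}, counted with multiplicity. The failure probability for a given $s\ge1$ is at most
\[
\binom{2p}{s}\binom{\Delta p}{Ks}\Bigl(\frac sp\Bigr)^{2Ks}
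\le\Bigl(\frac{2ep}{s}\Bigl(\frac{\tau^2s}{3p}\Bigr)^K\Bigr)^s
\le\bigl(2e\tau^23^{-K}\bigr)^s\le10^{-s}.
\]

(c) \emph{At most half of the triples contain an index that lies in more than $60\Delta$ triples.} An index of a given triple lies on average in at most $1+\Delta\le2\Delta$ triples. By Markov's inequality, the triple contains such an index with probability at most $1/10$. So (c) fails with probability at most $1/5$.

Since $1/9+1/9+1/5<1$, all three events hold for some outcome. Delete the triples described in (c). The remaining $N$ triples satisfy (i), (a) and (b).

Next choose the signs at random. For each $z\in\{\pm1\}^\nu$, Hoeffding's inequality bounds the probability that $|\Theta(z)|>3p\sqrt\Delta$ by $2e^{-9p/2}<2^{-3p}$. Since $\Theta$ is multilinear, we can therefore fix signs with
\begin{equation}\label{eq:flat}
|\Theta(z)|\le3p\sqrt\Delta\qquad\text{for all }z\in[-1,1]^\nu.
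\end{equation}

To prove (ii), normalize $\sum_{i\le2p}z_i^2=1$. Let
\[
U=\{i\le2p\mid |z_i|>\tau/\sqrt p\},\qquad U'=\{i\le2p\mid|z_i|>\tau^2/\sqrt p\}.
\]
Then $U'\subseteq U$ and $|U|\le p/\tau^2$. We split the terms of $\Theta$ into three groups.
\begin{itemize}
\item The terms with $\alpha_j,\beta_j\notin U'$. Set the coordinates in $U'$ to zero and rescale. By \eqref{eq:flat}, the sum of these terms has absolute value at most $3\tau^4\sqrt\Delta=3\Delta^{9/10}$.
\item The terms in which one of $\alpha_j,\beta_j$, say $i$, lies in $U'$ and the other lies outside $U$. Each has absolute value at most $z_i^2/\tau$. By (i), they contribute at most $60\Delta^{9/10}$.
\item The remaining terms, which all have $\alpha_j,\beta_j\in U$. By (b) and Hall's theorem, each can be assigned to one of these two indices so that no index receives more than $K$ terms. A term assigned to $i$, with other index $i'$, has absolute value at most $(\tau z_i^2+z_{i'}^2/\tau)/2$. These terms contribute at most $(\tau K+60\Delta/\tau)/2\le36\Delta^{9/10}$.
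\end{itemize}
Adding the three bounds proves (ii).

To prove (iii), for $E\subseteq[N]$ let $\partial E$ be the symmetric difference of the triples $e_j$, $j\in E$. If $|E|\le\rho$, then by (a) at least $2\cdot\frac74|E|-3|E|$ indices occur exactly once in these triples. Thus $|\partial E|\ge|E|/2$. In particular, $\partial$ is injective on sets of size at most $\rho/2$. Define
\[
\mL(z^{\partial E})=\prod_{j\in E}\sigma_j\qquad\text{for }|E|\le\rho/2,
\]
and let $\mL$ vanish on all other multilinear monomials. Then $\mL(1)=1$ and $\mL(\Theta)=N$.

Let $d=\lfloor\rho/16\rfloor\ge\rho/32\ge\nu/(700\Delta)^4$. For $|S|,|T|\le d$, write $S\sim T$ if $S\triangle T=\partial E$ with $|E|\le\rho/2$. In that case $|E|\le2|\partial E|\le4d\le\rho/4$. Hence $\sim$ is an equivalence relation, and on the class of a set $S_0$ we have
\[
\mL(z^{S\triangle T})=\mL(z^{S\triangle S_0})\,\mL(z^{T\triangle S_0}).
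\]
So the moment matrix of order $d$ is block diagonal with PSD blocks of rank one.
\end{proof}

For $z\in\{\pm1\}^\nu$, let $\viol(z)=(N-\Theta(z))/2$ be the number of violated equations. By Lemma~\ref{lem:xor},
\begin{equation}\label{eq:viol}
\viol(z)\ge\Bigl(\frac12-\frac{200}{\Delta^{1/10}}\Bigr)N,\qquad \mL(\viol)=0.
\end{equation}
For $\Delta_0=800^{10}$ the first bound reads $\viol(z)\ge N/4$.

\subsection{The lower bound}
We store a symbol from a large alphabet in a single real coordinate. The next lemma evaluates an arbitrary function of that symbol by an expression that is affine in the auxiliary variables. For $R\ge1$ and $\phi:\{0,\ldots,R\}\to[0,\frac12]$, put
\[
\psi_\phi(s,\xi)=s^2+\phi(0)+\sum_{i=1}^R\xi_i\bigl(2i-1-2s+\phi(i)-\phi(i-1)\bigr),
\qquad s\in\RR,\ \xi\in[0,1]^R.
\]
Let $\xi^{[k]}$ be the vector with $k$ ones followed by zeros.

\begin{lemma}\label{lem:env}
We have $\psi_\phi(s,\xi^{[k]})=(s-k)^2+\phi(k)$ for $0\le k\le R$. Moreover, for all $s\in\RR$ and $\xi\in[0,1]^R$,
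\[
\min_{0\le k\le R}\bigl((s-k)^2+\phi(k)\bigr)\le\psi_\phi(s,\xi)\le2s^2+3R^2.
\]
\end{lemma}
\begin{proof}
The identity follows by telescoping. The coefficient of $\xi_i$ increases with $i$, because the second differences of $\phi$ are at least $-1$. Hence the minimum over $\xi$ is attained at some $\xi^{[k]}$. Finally, $\psi_\phi\le s^2+R^2+2R|s|+(R+1)/2\le2s^2+3R^2$.
\end{proof}

We can now prove that Theorem~\ref{th:upper}(ii) has the optimal form.

\begin{theorem}\label{th:lower}
There are absolute constants $c,\eps_0,m_0>0$ with the following property. Let $m,w\ge1$ with $m+w\ge m_0$, and let $0<\eps\le\eps_0$. Then there are $t\le(m+w)/\eps$ cliques of size at most $w$, satisfying the RIP, for which every $\eps$-accurate test with $D\ge2$ has size at least
\[
\eps^{-c(m+w)}.
\]
If $m\ge w$, the cliques can be taken to be distinct singletons, and the bound also holds for $D=1$.
\end{theorem}
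\begin{proof}
Take the system of Lemma~\ref{lem:xor} with $\Delta=\Delta_0$ and $p=\lfloor(\max\{m,w\}-1)/3\rfloor$. This is possible if $m_0$ is large. Then $N\ge\nu$, and $d/\nu$ is bounded below by a positive absolute constant. Let $q=2^\ell$ be a parameter, to be chosen below. We use the inner product gadget with $b=q-1$, and identify $\X$ with $\{0,\ldots,q-1\}$ through binary expansions.

\emph{Step 1: a family of quadratic polynomials.} For $v\in\RR^\nu$, put
\[
s_j(v)=v_{\alpha_j}+qv_{\beta_j}+q^2v_{\gamma_j}\qquad(j\in[N]).
\]
For $a\in\X^\nu$, the integer $s_j(a)$ determines $a_{\alpha_j}$, $a_{\beta_j}$ and $a_{\gamma_j}$. So for each $y\in[b]^\nu$ there is a function $\phi_{j,y}:\{0,\ldots,q^3-1\}\to\{0,\frac12\}$ such that $\phi_{j,y}(s_j(a))=\frac12$ exactly when $\chi_y(a)$ violates the $j$-th equation. Define
\[
P_y(v,\xi)=\sum_{j=1}^N\psi_{\phi_{j,y}}\bigl(s_j(v),\xi_j\bigr)
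+(180\Delta q^4+1)\sum_{i=1}^\nu\psi_0(v_i,\xi'_i)-\frac N{16}.
\]
Here $\psi_0$ corresponds to the zero function on $\X$. The vector $\xi$ collects the disjoint groups of variables $\xi_j\in[0,1]^{q^3-1}$ and $\xi_i'\in[0,1]^{q-1}$. It has $t=N(q^3-1)+\nu(q-1)$ coordinates. The polynomial $P_y$ has degree two and is affine in $\xi$.

For $a\in\X^\nu$, let $\xi(a)$ be given by $\xi_j=\xi^{[s_j(a)]}$ and $\xi_i'=\xi^{[a_i]}$. This point does not depend on $y$. By Lemma~\ref{lem:env},
\begin{equation}\label{eq:slack}
P_y(a,\xi(a))=f(\chi_y(a)),\qquad\text{where}\quad f=\frac12\viol-\frac N{16}.
\end{equation}

\emph{Step 2: two-sided bounds.} Fix $v\in\RR^\nu$ and $\xi\in[0,1]^t$, and let $a\in\X^\nu$ be nearest to $v$. By Lemma~\ref{lem:env}, $\psi_0(v_i,\xi_i')\ge(v_i-a_i)^2$. For every integer $k\ne s_j(a)$ we have $(s_j(v)-k)^2+(s_j(v)-s_j(a))^2\ge\frac12$. Hence Lemma~\ref{lem:env} also gives
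\[
\psi_{\phi_{j,y}}\bigl(s_j(v),\xi_j\bigr)\ge\phi_{j,y}(s_j(a))-s_j(v-a)^2.
\]
By Lemma~\ref{lem:xor}(i), $\sum_js_j(u)^2\le180\Delta q^4\|u\|^2$ for all $u\in\RR^\nu$. Summing, and using $\viol\ge N/4\ge\nu/4$, we obtain
\begin{equation}\label{eq:Plow}
P_y(v,\xi)\ge f(\chi_y(a))+\|v-a\|^2\ge\frac{\nu}{16}+\|v-a\|^2.
\end{equation}
We also have $\nu+\|v\|^2\le3q^2\nu+2\|v-a\|^2$. Together with the upper bound in Lemma~\ref{lem:env}, this gives an absolute constant $C_1\ge\Delta$ such that
\begin{equation}\label{eq:Pboth}
\frac{\nu+\|v\|^2}{48q^2}\le P_y(v,\xi)\le C_1q^6\bigl(\nu+\|v\|^2\bigr).
\end{equation}
Let $q$ be the largest power of two with $48C_1q^8\le1/\eps$. Then $t\le C_1\nu q^3\le(m+w)/\eps$.

\emph{Step 3: the sparse polynomial matrices.} We identify any box with $[-1,1]^n$ by affine changes of the individual variables.

Suppose first that $m\ge w$, so that $m\ge\nu+1$. Define $F_y(\xi)\in\bS^{\nu+1}$ by
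\[
\begin{bmatrix}\sqrt\nu\\ v\end{bmatrix}^\intercal F_y(\xi)\begin{bmatrix}\sqrt\nu\\ v\end{bmatrix}
=\frac{P_y(v,\xi)}{C_1q^6}\qquad\text{for all }v\in\RR^\nu.
\]
This matrix is affine in $\xi$, so it is sparse for the $t$ singleton cliques. By \eqref{eq:Pboth}, homogeneity and continuity, $\eps I\preceq F_y\preceq I$ on $[0,1]^t$. Enlarge $F_y$ to size $m$ by a direct sum with an identity matrix. For $a\in\X^\nu$, let $\ell_a(F)$ be $C_1q^6$ times the value of the quadratic form of $F(\xi(a))$ at $(\sqrt\nu,a,0,\ldots,0)$.

Suppose next that $w>m$, so that $w\ge\nu+1$. Regard $(v,\xi)\in[0,q]^\nu\times[0,1]^t$ as the variables. Take the $t$ cliques formed by all coordinates of $v$ and one coordinate of $\xi$. They satisfy the RIP and have size $\nu+1$. By \eqref{eq:Plow} and \eqref{eq:Pboth}, the matrix
\[
F_y=\frac{P_y}{2C_1q^8\nu}\,I_m
\]
satisfies \eqref{eq:margin}. Let $\ell_a(F)$ be $2C_1q^8\nu$ times the first diagonal entry of $F(a,\xi(a))$.

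\emph{Step 4: conclusion.} Let $\mC$ be an $\eps$-accurate test of size $r$. In both cases $F_y\in\mC$, and the functions $\ell_a$ are nonnegative on $\mC$. By \eqref{eq:slack}, $\ell_a(F_y)=M_f(a,y)$. Moreover, $0\le f\le N/2$ and $\mL(f)=-N/16$.

Our choice of $q$ gives $q>\frac12(48C_1\eps)^{-1/8}$. Thus, if $\eps_0$ is small enough, then $bd^2/(16\nu^2)\ge\eps^{-1/9}$. Lemma~\ref{lem:factor} and Theorem~\ref{th:lift} now yield
\[
r+1\ge\tfrac18\,\eps^{-d/36}.
\]
Since $d$ is at least a positive absolute constant times $m+w$, the theorem follows for suitable $c$ and $m_0$.
\end{proof}

\section{Further applications}\label{sec:app}
In this section we use the index gadget. Thus $a=(a_{ij})\in\{\pm1\}^{\nu\times b}$, and $\chi_y(a)=(a_{1y_1},\ldots,a_{\nu y_\nu})$. For the systems of Lemma~\ref{lem:xor} we take
\begin{equation}\label{eq:b}
b=256\,(700\Delta)^8,
\end{equation}
so that Theorem~\ref{th:lift} gives $\prank M_f\ge2^d\delta/\max f$.

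\subsection{The matrix cube problem}
The matrix cube problem asks whether a pencil $A_0+\sum_ix_iA_i$ with coefficients in $\bS^m$ is PSD on the unit cube. It is the case of Definition~\ref{def:test} with $D=1$ and singleton cliques. Call a test \emph{$\theta$-tight} if it contains every pencil that is positive definite on $[-\theta,\theta]^n$.

Ben-Tal and Nemirovski \cite{BTN} gave a test of polynomial size with $\theta=O(\sqrt m)$. Helton, Klep, McCullough and Schweighofer \cite{HKMS} showed that their analysis is sharp for that particular test. We show that a polynomial loss is unavoidable for every test of polynomial size.

\begin{theorem}\label{th:cube}
There is an absolute constant $C$ such that, for all $\theta\ge2$ and $m\ge\theta^C$, every $\theta$-tight test for $m\times m$ pencils in $m$ variables has size at least $2^{m/\theta^C}$. In particular, a factor $\theta\le m^{1/(2C)}$ requires size $2^{\sqrt m}$.
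\end{theorem}
\begin{proof}
Take $\Delta=\lceil(500\theta)^{10}\rceil$, the number $b$ in \eqref{eq:b}, and $p=\lfloor m/(2b)\rfloor$. If $C$ is large enough, then Lemma~\ref{lem:xor} applies and gives $d\ge m/\theta^C+6$.

Let $H(\bx)\in\bS^{2p}$ be the linear pencil in $p$ variables with $u^\intercal H(\bx)u=\Theta(u,\bx)$. Put $\mu=100\,\theta\Delta^{9/10}\le\Delta/5$. By Lemma~\ref{lem:xor}(ii), $\mu I-H(\bx)\succeq0$ on $[-\theta,\theta]^p$. The function $f=2p\mu+p-\Theta$ on $\{\pm1\}^\nu$ satisfies
\[
0\le f\le4p\mu+p\le\Delta p,\qquad \mL(f)=2p\mu+p-N\le-\Delta p/20.
\]

Label $2pb$ of the $m$ rows by the pairs $(i,j)$ with $i\le2p$ and $j\in[b]$. Label $pb$ of the $m$ variables by the pairs $(i,j)$ with $2p<i\le3p$ and $j\in[b]$. For $y\in[b]^\nu$, place the pencil $\mu I-H$ on the rows, columns and variables labeled $(i,y_i)$, put zeros elsewhere, and add $I_m/(2b)$. The resulting pencil $F_y$ is positive definite on $[-\theta,\theta]^m$, so it belongs to the test.

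For $a\in\{\pm1\}^{\nu\times b}$, define $v(a),\bx(a)\in\RR^m$ by putting $a_{ij}$ in the position labeled $(i,j)$ and zeros in the unlabeled positions. Since $\|v(a)\|^2=2pb$, we get
\[
v(a)^\intercal F_y(\bx(a))\,v(a)=2p\mu-\Theta(\chi_y(a))+p=M_f(a,y).
\]
By Lemma~\ref{lem:factor} and Theorem~\ref{th:lift}, the size $r$ of the test satisfies $r+1\ge2^d/20$.
\end{proof}

\subsection{Polytopes and constraint satisfaction}
The cut polytope is affinely isomorphic to $\mathrm{CUT}_n=\operatorname{conv}\{aa^\intercal\mid a\in\{\pm1\}^n\}$. The stable set polytope of a graph is the convex hull of the indicator vectors of its stable sets. Both have at most $2^n$ vertices, so the following bounds are optimal up to the constant in the exponent. Note that Lemma~\ref{lem:factor} also applies with the roles of $a$ and $y$ exchanged, since PSD rank is invariant under transposition.

\begin{corollary}\label{cor:poly}
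There is $c>0$ such that, for all large $n$, every semidefinite representation of the following polytopes has size at least $2^{cn}$:
\begin{enumerate}[\upshape (i)]
\item the cut polytope $\mathrm{CUT}_n$;
\item the stable set polytope of some graph with $n$ vertices.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) For odd $\nu\ge3$, Grigoriev \cite{GriK} and Laurent \cite{Laurent} constructed a pseudo-expectation of order $d=(\nu-1)/2$ with $\mL((\sum_iz_i)^2)=0$. The function $f=(\sum_iz_i)^2-1$ satisfies $0\le f\le\nu^2$ and $\mL(f)=-1$. Take $b=2304$. Since $d\ge\nu/3$, Theorem~\ref{th:lift} gives $\prank M_f\ge2^d/\nu^2$.

Regard $a$ as a vector in $\{\pm1\}^{\nu b}$. For each $y$, the entry $M_f(a,y)$ is an affine function of $aa^\intercal$, and this function is nonnegative on $\mathrm{CUT}_{\nu b}$. Take the largest odd $\nu$ with $\nu b\le n$. Since $\mathrm{CUT}_{\nu b}$ is a projection of $\mathrm{CUT}_n$, Lemma~\ref{lem:factor} gives the claim.

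(ii) Use Lemma~\ref{lem:xor} with $\Delta=\Delta_0$, and take $b$ as in \eqref{eq:b}. Form a graph whose vertices are the pairs $(j,\pi)$, where $j\in[N]$ and $\pi\in\{\pm1\}^{e_j\times[b]}$. Join two vertices if their partial assignments disagree at a common position. There are $8^bN=O(\nu)$ vertices.

Call $(j,\pi)$ \emph{good for $y$} if $\prod_{i\in e_j}\pi_{iy_i}=\sigma_j$. A stable set contains at most one vertex for each $j$, and its partial assignments have a common extension. By \eqref{eq:viol}, it contains at most $3N/4$ vertices that are good for $y$. This is a valid inequality for the polytope. At the stable set formed by the restrictions of $a$, its slack is $M_f(a,y)$ with $f=\viol-N/4$. Here $0\le f\le N$ and $\mL(f)=-N/4$, so $\prank M_f\ge2^d/4$. Choose $p$ as large as possible, add isolated vertices to reach $n$ vertices, and apply Lemma~\ref{lem:factor}.
\end{proof}

Finally, consider a Boolean constraint satisfaction problem with a fixed set of predicates. For an instance $J$, let $J(a)$ be the fraction of constraints satisfied by the assignment $a$. A \emph{relaxation on $n$ variables} consists of a set $\mC$, a point $\iota(a)\in\mC$ for each assignment, and an affine function $\ell_J$ for each instance, such that $\ell_J(\iota(a))=J(a)$. For $0\le s\le c\le1$, it is a \emph{$(c,s)$-relaxation} if $\ell_J\le c$ on $\mC$ whenever $\max_aJ(a)\le s$. Part (i) below is a semidefinite counterpart of the theorem of \cite{KMR} for linear programs.

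\begin{corollary}\label{cor:csp}
The following statements hold.
\begin{enumerate}[\upshape (i)]
\item Suppose that an instance $J$ on $\nu$ variables has $\max J\le s$, while $\mL(J)\ge c+\delta$ for some $\delta>0$ and some pseudo-expectation of order $d$. Then, for $b\ge16\nu^2/d^2$, every $(c,s)$-relaxation on $b\nu$ variables has size at least $\delta\,(bd^2/(16\nu^2))^{d/4}-1$.
\item For fixed $0<\eta<1/4$, every $(1-\eta,\frac12+\eta)$-relaxation of Max-3XOR on $n$ variables has size $2^{\Omega(n)}$.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) Let $J_y$ be the copy of $J$ on the variables $a_{1y_1},\ldots,a_{\nu y_\nu}$. Then $c-\ell_{J_y}$ is nonnegative on $\mC$. Its value at $\iota(a)$ is $M_f(a,y)$, where $f=c-J$ takes values in $[0,1]$. Apply Lemma~\ref{lem:factor} and Theorem~\ref{th:lift}.

(ii) Take $\Delta=\lceil(200/\eta)^{10}\rceil$, the number $b$ in \eqref{eq:b}, and $p=\lfloor n/(3b)\rfloor$. By \eqref{eq:viol}, the instance $J=1-\viol/N$ has $\max J\le\frac12+\eta$ and $\mL(J)=1$. Apply (i) with $\delta=\eta$, fixing the unused variables.
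\end{proof}

\section{Conclusions}\label{sec:con}
The failure of the correlative-sparse matrix Positivstellensatz cannot be repaired cheaply by a different semidefinite certificate. With commuting summands, the matrix size enters the size of a certificate linearly. Without commutation, it plays the same role as the clique size: size $t\,\eps^{-O(m+w)}$ suffices, and size $\eps^{-\Omega(m+w)}$ is necessary in the worst case. The lower bound comes from a general passage from SOS degree to semidefinite size, which also gives exponential bounds for the matrix cube problem, the cut and stable set polytopes, and constraint satisfaction.

Our constants are not optimized. We do not determine the best constant in the exponent of Theorem~\ref{th:lower}, nor whether tests of polynomial size can improve the exponent $1/2$ for the matrix cube problem. It would also be of interest to prove a bound exponential in the treewidth for every individual sparsity graph.

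\end{document}
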